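\documentclass[reqno]{amsart}
\usepackage{amsfonts, amssymb, amsmath}

\title{Commutative Spectral Triples Without Regularity or Orientability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\epsilon}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
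\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We determine what remains of Connes' reconstruction theorem when the regularity and orientability axioms are both omitted. The order one and finiteness conditions alone make the spectrum a smooth manifold on a dense open set. This set is exactly the locus where a Lie algebra of derivations has locally constant rank.

Its complement need not be empty. We construct real, Lipschitz regular spectral triples that satisfy the dimension, order one, finiteness and absolute continuity conditions, and whose spectra have a Cantor set of singular points.
\end{abstract}

\maketitle

\section{Introduction}

In 1996 Connes \cite{Connes96} conjectured that closed manifolds can be recognised from a short list of conditions on a commutative algebra of operators and one self-adjoint operator. After an attempt by Rennie and V\'arilly \cite{RV06}, he proved this with two of the conditions strengthened \cite{Connes13}. In the last section of that paper he leaves open whether the strengthening is needed, and what happens when regularity is relaxed to Lipschitz regularity.

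Later work has turned to the role of orientability. \'Ca\'ci\'c \cite{Cacic} weakened this condition in order to treat almost-commutative geometries, and Rennie and V\'arilly \cite{RV07} showed that it fails for orbifolds. This leads to the problem studied here: is the spectrum still a manifold if regularity and orientability are removed altogether? We show that it is so on a dense open set, which we identify, and that it need not be so everywhere.

\subsection{Spectral Characterisation of Manifolds}

Throughout, $\A$ is a commutative $*$-algebra of bounded operators on a Hilbert space $\HH\neq 0$, containing the identity, and $D$ is a self-adjoint operator on $\HH$. We assume that $\A$ preserves $\HH_\infty:=\bigcap_m\dom D^m$. The norm closure of $\A$ is $C(X)$ for a compact space $X$, the {\em spectrum}. We write $\Pi_\Lambda$ for the spectral projection of $D$ onto $[-\Lambda,\Lambda]$, and $\NN(\Lambda)$ for its rank.

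\begin{defn}\label{defn_axioms}
For an integer $p\geq1$, Connes' conditions on $(\A,\HH,D)$ are as follows.
\begin{enumerate}
\item[(D)] {\em Dimension}: $\NN(\Lambda)=O(\Lambda^p)$ as $\Lambda\to\infty$.
\item[(O)] {\em Order one}: $[[D,a],b]=0$ on $\HH_\infty$, for all $a,b\in\A$.
\item[(R)] {\em Regularity}: all iterated commutators of $|D|$ with $a$ and with $[D,a]$ are bounded, for every $a \in \A$.
\item[(Or)] {\em Orientability}: there is a Hochschild $p$-cycle $c=\sum a^0\otimes\cdots\otimes a^p$ for which $\pi_D(c):=\sum a^0[D,a^1]\cdots[D,a^p]$ is the identity ($p$ odd) or a grading that anticommutes with $D$ ($p$ even).
\item[(F)] {\em Finiteness}: there are a projection $e=e^*\in M_n(\A)$, a module isomorphism $\HH_\infty\cong e\A^n$, and a finite Radon measure $\lambda$ on $X$, so that
$\langle\xi,\eta\rangle=\int_X\xi^*\eta\,d\lambda$ for all $\xi,\eta\in\HH_\infty$.
\item[(AC)] {\em Absolute continuity}: $\int a\,d\lambda=\Tr_\omega(a|D|^{-p})$ for all $a\in\A$, where $\Tr_\omega$ is a Dixmier trace.
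\end{enumerate}
The triple is {\em Lipschitz regular} if $[|D|,a]$ is bounded for every $a\in\A$.
\end{defn}

Conditions (F) and (AC) together form the fifth condition of \cite{Connes13}.

\begin{thm}[Connes]\label{thm_connes}
Suppose that all the conditions of Definition \ref{defn_axioms} hold, that $c$ is antisymmetric, and that {\rm (R)} extends to all $\A$-linear endomorphisms of $\HH_\infty$. Then $X$ is a closed oriented manifold and $\A=C^\infty(X)$.
\end{thm}

\subsection{New Results}

Our first theorem assumes only (O) and (F). Its statement involves two notions.

\subsubsection{Rank}
For $\xi\in\HH_\infty$, the map $a\mapsto\xi^*[iD,a]\xi$ is a derivation of $\A$ that preserves real elements. Let $\LL$ be the smallest set of derivations that contains these and is closed under sums, brackets, and multiplication by real elements of $\A$. The {\em rank} $\rho(x)$ at $x\in X$ is the dimension of the real vector space of functionals $a\mapsto(Za)(x)$, for $Z\in\LL$.

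\subsubsection{Classical points}
Call $x\in X$ {\em classical} if some open neighbourhood $W$ of $x$ has the structure of a smooth manifold, for which the elements of $\A$ supported in $W$ are exactly $C_c^\infty(W)$ and $\lambda|_W$ is a smooth positive density.

\begin{thm}\label{thm_structure}
Suppose that $(\A,\HH,D)$ satisfies {\rm (O)} and {\rm (F)}.
\begin{enumerate}
\item There is $q<\infty$ with $\NN(\Lambda)=O(\Lambda^q)$, and $\rho\leq q$ for every such $q$.
\item A point $x$ is classical if and only if $\rho$ is constant near $x$. In that case $\rho(x)$ is the dimension of $X$ at $x$.
\item The classical points form a dense open set $\Omega$. Over $\Omega$, the projection $e$ defines a smooth Hermitian bundle, on which $D$ is a first-order differential operator. The vector fields $\xi^*[iD,\cdot\,]\xi$ satisfy H\"ormander's bracket condition on $\Omega$.
\end{enumerate}
In particular, if $\rho$ is locally constant, then $X$ is a closed manifold, with components of possibly different dimensions, and $\A=C^\infty(X)$.
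\end{thm}

Neither ellipticity nor compactness of the resolvent is assumed here. Our second theorem shows that $\Omega\neq X$ is possible, even when several further conditions are imposed. Put $\T=\R/2\pi\Z$. For a closed set $K\subset\T$, let $X_K$ be obtained from $\T\times\T^2$ by collapsing each torus $\{x\}\times\T^2$, for $x\in K$, to a point.

\begin{thm}\label{thm_example}
Let $K\subset\T$ be a nonempty closed set of Lebesgue measure zero. There is a spectral triple with spectrum $X_K$ so that
\begin{enumerate}
\item {\rm (D)}, {\rm (O)}, {\rm (F)} and {\rm (AC)} hold with $p=3$, and $\HH_\infty$ is free of rank two;
\item the triple is Lipschitz regular;
\item $[D,a]^2\in\A$ for all $a\in\A$, and there is an antiunitary $J$ with $J^2=-1$, $JD=DJ$, and $JaJ^{-1}=a^*$.
\end{enumerate}
The space $X_K$ is not locally Euclidean at any point of $K$.
\end{thm}

So regularity and orientability cannot both be omitted from Theorem \ref{thm_connes}. The rank explains what orientability contributes.

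\begin{cor}\label{cor_oriented}
If {\rm (D)}, {\rm (O)}, {\rm (Or)} and {\rm (F)} hold, then $\rho\equiv p$. Hence $X$ is a closed oriented $p$-manifold and $\A=C^\infty(X)$.
\end{cor}

Together, the last two statements describe what happens under Lipschitz regularity: reconstruction holds with orientability, and can fail without it.

\begin{rmk}
Orbifolds do not give examples of this kind. Suppose that a finite group $G$ acts effectively, but not freely, on a closed connected manifold $M$, and that $\A=C^\infty(M)^G$ acts on the sections of a bundle over $M$. The $\A$-valued inner product then loses rank at the exceptional orbits, so (F) fails.
\end{rmk}

\subsection{Regarding the proofs}

The derivations $\xi^*[iD,\cdot\,]\xi$, the Fr\'echet structure of $\A$, and the use of flows all come from \cite{Connes13}, and the smooth functional calculus comes from \cite{RV06}. Connes constructs flows from the strengthened regularity condition. We obtain them instead by averaging the wave group against a reflection. This combines Trotter's product formula \cite{Trotter} with the energy estimates for symmetric hyperbolic systems \cite{Chernoff}. Brackets are then treated as in Sussmann's orbit theorem \cite{Sussmann}.

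Before this, we bound the rank by a growth condition, and invert a Jacobi matrix to obtain frames dual to coordinate functions. These two steps have counterparts for Weaver's derivations \cite{Weaver} on doubling metric spaces; see \cite{Gong}. Our rank bound uses integration by parts in the manner of Malliavin \cite{Malliavin}.

In Theorem \ref{thm_example}, a degenerating metric confines every nonzero Fourier mode and lets the zero mode pass. For Laplacians on surfaces this effect was studied by Boscain and Prandi \cite{BP}. Condition (AC) leads us to keep the volume form fixed. We do so by stretching and compressing a torus in two irrational directions, as in Sol geometry.

\begin{ques}
Do {\rm (D)}, {\rm (O)}, {\rm (F)} and {\rm (AC)} imply that $\lambda(X\setminus\Omega)=0$?
\end{ques}

{\bf Plan of the Paper}.\ Section \S\ref{sect_prelim} sets up a calculus on $\A$ and bounds the rank. Charts are constructed in Section \S\ref{sect_constant}. Section \S\ref{sect_nec} completes the proofs of Theorem \ref{thm_structure} and Corollary \ref{cor_oriented}, and Section \S\ref{sect_example} contains the examples.

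\section{Preliminaries}\label{sect_prelim}

Conditions (O) and (F) are assumed in Sections \S\ref{sect_prelim}--\ref{sect_nec}. Supports are closed, and $\|\cdot\|$ is the norm of $L^2(\lambda)$.

\subsection{Derivations}

Condition (F) identifies $\HH$ with $eL^2(\lambda)^n$, with $C(X)$ acting by multiplication. This action is faithful, so $\lambda$ has full support and the integer-valued function $\tau:=\tr e$ has no zeros. Thus $\tau^{-1}$ is a polynomial in $\tau$, and lies in $\A$.

Extend $iD$ by zero on $(1-e)\A^n$, to get a skew-symmetric operator $L$ on $\A^n$. By (O) we have $[L,a]\in M_n(\A)$, and this matrix is Hermitian when $a$ is real. Fix unit vectors $u_j\in\C^n$ so that the matrices $u_ju_j^*$ form a basis of the Hermitian matrices, and let $Q_j$ be the dual basis for the trace pairing. Putting $\delta_ja:=u_j^*[L,a]u_j$, we have
\begin{equation}\label{eq_L}
[L,a]=\sum_j(\delta_ja)\,Q_j,\qquad L=\sum_jQ_j\delta_j+V_0,\quad V_0\in M_n(\A).
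\end{equation}
The $\delta_j$ therefore generate $\LL$. Regarding $u_j$ as a constant section, skew-symmetry gives
$$
\int\delta_ja\,d\lambda=\langle u_j,L(au_j)\rangle-\langle u_j,aLu_j\rangle=-\int 2a\re(u_j^*Lu_j)\,d\lambda.
$$

Let $\PP$ be the algebra of operators on $\A$ generated by multiplications and by the $\delta_j$. Its elements are sums $\sum c_\alpha\delta^\alpha$, where $c_\alpha\in\A$ and $\delta^\alpha$ is a word in the $\delta_j$. By the last identity, each $P\in\PP$ has a transpose $P^t\in\PP$, with $\int(Pa)b\,d\lambda=\int aP^tb\,d\lambda$. In particular each $Z\in\LL$ has a real {\em divergence} $\dv Z\in\A$, with $Z^t=-Z-\dv Z$.

\subsection{Smoothness}

Call $f\in L^2(\lambda)$ {\em weakly smooth} if for every $P\in\PP$ the functional $a\mapsto\int f\,Pa\,d\lambda$ is bounded for the norm $\|a\|$.

\begin{lemma}\label{lemma_weak}
A weakly smooth function agrees a.e.\ with an element of $\A$.
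\end{lemma}

\begin{proof}
Let $e_k$ be the $k$th column of $e$. By \eqref{eq_L}, the functional $\eta\mapsto\langle fe_k,D^m\eta\rangle$ on $\HH_\infty$ is bounded for the norm of $\HH$. Since $\HH_\infty$ is a core for $D^m$, we get $fe_k\in\dom D^m$ for all $m$. So $fe_k\in e\A^n$, and $f=\tau^{-1}\tr(fe)\in\A$.
\end{proof}

Give $\A$ the topology defined by the seminorms $\|\delta^\alpha a\|$.

\begin{lemma}\label{lemma_frechet}
The following hold.
\begin{enumerate}
\item $\A$ is a Fr\'echet algebra, and there is $k_0$ with
\begin{equation}\label{eq_sobolev}
\|a\|_\infty\leq C\sum_{|\alpha|\leq k_0}\|\delta^\alpha a\|.
\end{equation}
The induced topology on $\HH_\infty=e\A^n$ is that of the seminorms $\|D^m\xi\|$.
\item $\NN(\Lambda)=O(\Lambda^q)$ for some $q$. Bounded subsets of $\A$ are relatively compact, and $X$ is metrizable.
\item If $\varphi=(\varphi_1,\dots,\varphi_d)$ are real elements of $\A$ and $F\in C^\infty(\R^d)$, then $F(\varphi)\in\A$, and $ZF(\varphi)=\sum_i\partial_iF(\varphi)Z\varphi_i$ for all $Z\in\LL$.
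\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(a_j)$ be a Cauchy sequence, with limit $f$ in $L^2$. Then $\int fPb\,d\lambda=\lim\int(P^ta_j)b\,d\lambda$, so $f$ is weakly smooth and lies in $\A$. Transposing again identifies the limit of $Pa_j$ as $Pf$. Thus $\A$ is complete. The inclusion $\A\to C(X)$ has closed graph, which gives \eqref{eq_sobolev}, and with it the continuity of the product. On $\HH_\infty$ the seminorms $\|D^m\xi\|$ are continuous and define a complete topology, so the open mapping theorem applies.

(2) By (1) there is $m$ with $\|\xi\|_\infty\leq C\Lambda^m\|\xi\|$ on the range of $\Pi_\Lambda$, for $\Lambda\geq1$. An orthonormal family $(\xi_j)$ in this range therefore satisfies $\sum_j|\xi_j(x)|^2\leq nC^2\Lambda^{2m}$ at every $x$. Integrating gives the bound on $\NN$. So $D$ has compact resolvent, $\HH_\infty$ is separable, and its bounded sets are relatively compact. Both properties pass to $\A$, which the map $a\mapsto ae$ embeds as a closed subspace of $\HH_\infty^n$. Hence $C(X)$ is separable.

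(3) Approximate $F$ by polynomials in $C^\infty$, on a cube containing $\varphi(X)$, and use completeness.
\end{proof}

By (3), $\A$ contains cutoff functions and partitions of unity, and its nowhere vanishing elements are invertible. It follows that operators in $\PP$ are local.

\subsection{Frames \& Rank}

\begin{lemma}\label{lemma_frame}
If $\rho(x_0)\geq d$, then there are an open set $U\ni x_0$, real elements $\varphi_1,\dots,\varphi_d$ of $\A$, and $Y_1,\dots,Y_d\in\LL$, so that $Y_i\varphi_j=\delta_{ij}$ on $U$. In particular $\rho$ is lower semicontinuous. If $\rho\equiv d$ on $U$, then
\begin{equation}\label{eq_frame}
Z=\sum_i(Z\varphi_i)\,Y_i\quad\text{and}\quad[Y_i,Y_j]=0\qquad\text{on }U,\text{ for all }Z\in\LL.
\end{equation}
\end{lemma}

\begin{proof}
Choose $Z_i\in\LL$ and real $\varphi_j$ so that the Jacobi matrix $[Z_i\varphi_j]$ is invertible at $x_0$. Near $x_0$, its inverse agrees with a real matrix over $\A$. Apply that matrix to $(Z_i)$ to get $(Y_i)$. If $\rho\equiv d$ on $U$, then an element of $\LL$ that annihilates all $\varphi_j$ on $U$ vanishes there. This gives \eqref{eq_frame}.
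\end{proof}

For $\beta\in\Z_{\geq0}^d$ we write $Y^\beta=Y_1^{\beta_1}\cdots Y_d^{\beta_d}$.

\begin{lemma}\label{lemma_rank}
If $\NN(\Lambda)=O(\Lambda^q)$, then $\rho\leq q$.
\end{lemma}

\begin{proof}
Take $U$, $\varphi$ and $Y_i$ as in Lemma \ref{lemma_frame}, with $d\geq1$. For $w\in\A$ supported in $U$, let $\nu_w:=\varphi_\#(w\lambda)$. Then
$$
\int\partial^\beta F\,d\nu_w=\int w\,Y^\beta(F(\varphi))\,d\lambda=\int F(\varphi)\,(Y^\beta)^tw\,d\lambda.
$$
All derivatives of $\nu_w$ are thus finite measures, so $\nu_w$ has a smooth density with compact support.

Fix a nonzero $\xi\in\HH_\infty$ supported in $U$. The density of $\nu_{|\xi|^2}$ has a positive lower bound on some cube $Q$. Moreover
$$
D(F(\varphi)\xi)=F(\varphi)D\xi+\sum_i\partial_iF(\varphi)[D,\varphi_i]\xi.
$$
For $F\in C_c^\infty(Q)$ we therefore have $\|F(\varphi)\xi\|\geq c\|F\|_{L^2(Q)}$ and $\|D(F(\varphi)\xi)\|\leq C\|F\|_{H^1(Q)}$. Now let $F$ range over the span of $c\Lambda^d$ disjoint translates of a bump function of width $1/\Lambda$. The min-max principle gives $\NN(C\Lambda)\geq c\Lambda^d$, so $d\leq q$.
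\end{proof}

\section{The Case of Constant Rank}\label{sect_constant}

In this section we prove the following statement.

\begin{thm}\label{thm_chart}
If $\rho\equiv d$ near $x_0$, then $x_0$ is classical, and $X$ has dimension $d$ at $x_0$.
\end{thm}

Fix $U\ni x_0$, $\varphi$ and $Y_i$ satisfying \eqref{eq_frame}, with $\varphi(x_0)=0$. The argument has three parts:
\begin{enumerate}
\item the operators whose Cauchy problem is solvable in $\A$ form a vector space;
\item this space contains $L$, and averaging extracts from $L$ a flow for each $Y_i$;
\item measurable functions that are invariant under these flows are continuous, which forces $\varphi$ to be locally injective.
\end{enumerate}

\subsection{Solvable operators}

For any $\ell\geq1$, consider operators
\begin{equation}\label{eq_T}
T=\sum_iB_iY_i+V,\qquad B_i=B_i^*\in M_\ell(\A),\quad V\in M_\ell(\A).
\end{equation}
By \eqref{eq_frame}, both $L$ and the elements of $\LL$ have this form on sections supported in $U$. A {\em solution} is a $C^1$ curve $\xi(t)$ in $\A^\ell$, supported in a fixed compact subset of $U$, with $\xi'=T\xi$.

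\begin{defn}
$T$ is {\em solvable} if for each compact $K\subset U$ there is $\e>0$ so that every $\xi_0\in\A^\ell$ supported in $K$ is the initial value of a solution on $[-\e,\e]$.
\end{defn}

On sections supported in $U$, the topology of $\A^\ell$ is defined by the norms $\|\xi\|_k^2:=\sum_{|\beta|\leq k}\|Y^\beta\xi\|^2$.

\begin{lemma}\label{lemma_energy}
Let $\xi(t)$ be a solution for $T$.
\begin{enumerate}
\item $\|\xi(t)\|_k\leq e^{C_k|t|}\|\xi(0)\|_k$, where $C_k$ is uniform when the coefficients of $T$ range over a bounded subset of $M_\ell(\A)$.
\item Let $\psi\in\A$ be real, and let $c\geq\|[T,\psi]\|_\infty$. If $\xi(0)$ is supported in $\{\psi\leq r\}$, then $\xi(t)$ is supported in $\{\psi\leq r+c|t|\}$.
\end{enumerate}
Part {\rm (2)} also holds for $\xi(t)=e^{tL}\xi_0$, with any $\xi_0\in\A^n$.
\end{lemma}

\begin{proof}
Let $T^\dagger$ be the formal adjoint. Since the $B_i$ are Hermitian, $T+T^\dagger$ is a matrix over $\A$. Since the $Y_i$ commute on $U$, the commutator $[Y^\beta,T]$ has order at most $|\beta|$ in the $Y_i$. Hence $|\frac{d}{dt}\|\xi\|_k^2|\leq2C_k\|\xi\|_k^2$, which gives (1).

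For (2), let $h$ be smooth and nondecreasing, zero on $(-\infty,r]$ and positive elsewhere. Evaluating $h$ and $h'$ at $\psi-ct$, we have
$$
\frac{d}{dt}\int h|\xi|^2d\lambda=-\int h'\,\xi^*\big(c+[T,\psi]\big)\xi\,d\lambda+\int h\,\xi^*(T+T^\dagger)\xi\,d\lambda\leq C\int h|\xi|^2d\lambda.
$$
Gronwall's inequality settles $t\geq0$, and $t\leq0$ is symmetric. The same computation applies to $L$ on all of $X$, since $t\mapsto e^{tL}\xi_0$ is smooth in $\A^n$ by Lemma \ref{lemma_frechet}(1).
\end{proof}

Given a compact $K\subset U$, we can choose a real $\psi\in\A$ with $\psi=0$ on $K$ and $\{\psi\leq1\}\subset U$. So Lemma \ref{lemma_energy} shows that $L$ is solvable. Operators of order zero are solvable by the exponential series. Solvability is also preserved under conjugation by unitary elements of $M_\ell(\A)$.

\begin{lemma}\label{lemma_trotter}
For each $\ell$, the solvable operators form a real vector space, which is closed under convergence of coefficients in $M_\ell(\A)$.
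\end{lemma}

\begin{proof}
Scalar multiples are handled by rescaling time. For the rest, let $T_\nu(t)$, $|t|\leq1$, be step functions whose values are solvable operators with coefficients in a fixed bounded set. Suppose that the coefficients of
$$
S_\nu(t):=\int_0^t(T_\nu(s)-T)\,ds
$$
tend to zero, uniformly in $t$. It suffices to show that $T$ is solvable. Indeed, constant functions $T_\nu$ give closedness, and alternating between $2T'$ and $2T''$ on intervals of length $1/\nu$ gives $T=T'+T''$.

Take $K$ and $\psi$ as above, and let $c\geq1$ bound all $\|[T_\nu(t),\psi]\|_\infty$. Given $\xi_0$ supported in $K$, solve $\xi_\nu'=T_\nu(t)\xi_\nu$ in successive small steps. By Lemma \ref{lemma_energy}(2), the support stays in the compact set $\{\psi\leq1\}$ for $|t|\leq1/c$, so $\xi_\nu$ exists on this whole interval. By Lemma \ref{lemma_energy}(1), both $\xi_\nu$ and $\xi_\nu'$ are bounded in $\A^\ell$, uniformly in $\nu$ and $t$. Lemma \ref{lemma_frechet}(2) and the Arzel\`a--Ascoli theorem give a subsequence that converges uniformly to a curve $\xi$. Since
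$$
\xi_\nu(t)-\xi_0-\int_0^tT\xi_\nu\,ds=S_\nu(t)\xi_\nu(t)-\int_0^tS_\nu\xi_\nu'\,ds\longrightarrow0,
$$
the limit is a solution for $T$.
\end{proof}

The next lemma passes from systems to scalar equations.

\begin{lemma}\label{lemma_compress}
If the operator \eqref{eq_T} is solvable, and if $u\in\A^\ell$ satisfies $|u|\equiv1$, then the scalar operator $\sum_i(u^*B_iu)Y_i$ is solvable.
\end{lemma}

\begin{proof}
Put $P=uu^*$. The reflection $R=2P-1$ is unitary, so
$$
T':=\tfrac12(T+RTR)=PTP+(1-P)T(1-P)
$$
is solvable. Let $\xi$ be a solution for $T'$ with $\xi(0)=au$. Then $f:=u^*\xi$ satisfies $f(0)=a$ and
$$
f'=u^*T(uf)=\sum_i(u^*B_iu)Y_if+(u^*Tu)f.
$$
The term of order zero is removed by Lemma \ref{lemma_trotter}.
\end{proof}

\subsection{Flows}

\begin{lemma}\label{lemma_flow}
Every $Z\in\LL$ is solvable. If $Z$ vanishes outside a compact subset of $U$, then there is a continuous flow $\Phi_t$ on $X$ so that $g_ta:=a\circ\Phi_t$ preserves $\A$, and $\frac{d}{dt}g_ta=Zg_ta=g_tZa$ holds in $\A$.
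\end{lemma}

\begin{proof}
{\em Step 1:\ Multiplication by functions}.\ Lemma \ref{lemma_compress}, applied to $L$ and $u_j$, shows that $\delta_j$ is solvable. If $Z$ is solvable, then so is $Z\oplus0$ on $\A^2$. For real $a\in\A$ with $\|a\|_\infty<1$, the section $u=(a,\sqrt{1-a^2})$ then shows that $a^2Z$ is solvable. Such squares span the real elements of $\A$, so $fZ$ is solvable for all real $f\in\A$.

\vspace{.05in}
{\em Step 2:\ Automorphisms}.\ Let $Z \in \LL$ be solvable and vanish outside a compact set $K\subset U$. Fix $\chi\in\A$, supported in $U$ and equal to $1$ near $K$. Then $Z$ annihilates $(1-\chi)a$. The solution starting from $\chi a$ is constant in time outside $K$, so it stays supported in $\operatorname{supp}\chi$ and extends to all times.

This defines a curve $g_ta$ with $\frac{d}{dt}g_ta=Zg_ta$ and $g_0a=a$. By Lemma \ref{lemma_energy}(1), it is unique, and the maps $g_t$ are equicontinuous for bounded $t$. Uniqueness implies that the $g_t$ form a group of $*$-automorphisms commuting with $Z$. They preserve invertibility, hence the supremum norm. So they come from a continuous flow $\Phi_t$ on $X$, which fixes $X\setminus K$ pointwise.

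\vspace{.05in}
{\em Step 3:\ Brackets}.\ Let $Z$ and $Z'$ be as in Step 2, and let $g_t$ be the group of $Z$. By \eqref{eq_frame} we have $[Z,Y_i]=\sum_lc_{il}Y_l$ on $X$, with $c_{il}$ supported in $U$. For $x\in X$ and $a\in\A$, the functions $y_i(t):=(g_tY_ig_{-t}a)(x)$ solve the linear system
$$
y_i'(t)=\sum_lc_{il}(\Phi_tx)\,y_l(t),
$$
whose coefficients do not depend on $a$. So at each point, $g_tY_ig_{-t}$ is a linear combination of the $Y_l$. The same is then true of $Z'_t:=g_tZ'g_{-t}$, which means that $Z'_t=\sum_l(Z'_t\varphi_l)Y_l$ on $U$.

This operator is solvable, as one sees by conjugating the group of $Z'$. The coefficients of $(Z'_t-Z')/t$ converge to those of $[Z,Z']$ as $t\to0$. So $[Z,Z']$ is solvable, by Lemma \ref{lemma_trotter}.

Now let $Z,Z'\in\LL$ be any solvable derivations, and let $K\subset U$ be compact. Choose a real cutoff $\chi$ supported in $U$, equal to $1$ near the set $\{\psi\leq1\}$ associated to $K$. By Lemma \ref{lemma_energy}(2), solutions for $[\chi Z,\chi Z']$ that start in $K$ stay in $\{\psi\leq1\}$ for a fixed positive time. They are therefore solutions for $[Z,Z']$.

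The solvable elements of $\LL$ thus include the $\delta_j$, and are closed under all the operations that generate $\LL$.
\end{proof}

\subsection{Flows induce charts}

\begin{proof}[Proof of Theorem \ref{thm_chart}]
{\em Step 1:\ A retraction}.\ Let $Z_i=\chi Y_i$, where the cutoff $\chi$ is supported in $U$ and equals $1$ near $x_0$. Let $\Phi^i_t$ and $g^i_t$ be as in Lemma \ref{lemma_flow}. For $x$ near $x_0$ and small $t$, we have
$$
\frac{d}{dt}(g^i_tZ_jg^i_{-t}a)(x)=([Z_i,Z_j]g^i_{-t}a)(\Phi^i_tx)=0.
$$
So $[g^i_t,Z_j]b$ vanishes near $x_0$ for all $b\in\A$. This in turn gives $\frac{d}{ds}(g^j_{-s}g^i_tg^j_sa)(x)=0$ for small $s$, so the flows commute locally. Put $\Phi_t=\Phi^1_{t_1}\circ\cdots\circ\Phi^d_{t_d}$ for $t\in\R^d$. For $x$ near $x_0$ and small $t,t'$, it follows that
$$
\Phi_t\Phi_{t'}x=\Phi_{t+t'}x\quad\text{and}\quad\varphi(\Phi_tx)=\varphi(x)+t.
$$
On a small open set $W\ni x_0$, define $\pi(x):=\Phi_{-\varphi(x)}(x)$. This map is continuous and locally invariant under the flows. It takes values in $\varphi^{-1}(0)$ and fixes $W\cap\varphi^{-1}(0)$. When $d=0$, it is the identity.

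\vspace{.05in}
{\em Step 2:\ Invariant functions}.\ Let $E\subset X$ be a Borel set, and put $h=1_E\circ\pi$ on $W$. We claim that
\begin{equation}\label{eq_invariant}
\int h\,(Y_i+\dv Y_i)a\,d\lambda=0\qquad\text{for all }a\in\A\text{ supported in }W.
\end{equation}
Put $j_t:=\exp\int_0^tg^i_s(\dv Z_i)\,ds$. For $b\in\A$, the function $(g^i_tb)j_t$ solves $f'=(Z_i+\dv Z_i)f$, so its integral is constant. Thus
$$
\int(b\circ\Phi^i_t)\,j_t\,d\lambda=\int b\,d\lambda
$$
for all $b\in\A$, and hence for all bounded Borel $b$. Take $b=ha$. For small $t$ we have $b\circ\Phi^i_t=h\,g^i_ta$, and differentiating at $t=0$ gives \eqref{eq_invariant}.

Let $\chi_1\in\A$ be supported in $W$ and equal to $1$ near $x_0$. By \eqref{eq_frame} and the Leibniz rule, every $P\in\PP$ satisfies
$$
\chi_1Pa=ca+\sum_i(Y_i+\dv Y_i)P_ia,
$$
where $c\in\A$ and $P_i\in\PP$ have coefficients supported in $W$. So $\chi_1h$ is weakly smooth. By Lemma \ref{lemma_weak}, it agrees a.e.\ with a continuous function.

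\vspace{.05in}
{\em Step 3:\ Injectivity}.\ Suppose that $x_0$ is the limit of distinct points $x_m\neq x_0$ of $W\cap\varphi^{-1}(0)$. Choose pairwise disjoint open sets $E_m\ni x_m$, and put $E=\bigcup_mE_{2m}$. Then $h=1$ near each $x_{2m}$, and $h=0$ near each $x_{2m+1}$. As $\lambda$ has full support, this contradicts Step 2.

So $x_0$ is isolated in $\varphi^{-1}(0)$, and $\pi\equiv x_0$ near $x_0$. Hence $\varphi$ is a homeomorphism from a neighbourhood of $x_0$ onto an open subset of $\R^d$, with inverse $t\mapsto\Phi_tx_0$. In this chart $Y_i=\partial_i$, so all elements of $\A$ are smooth there. Conversely, compactly supported smooth functions on the chart lie in $\A$, by Lemma \ref{lemma_frechet}(3).

Finally, $\partial_i\lambda=(\dv Y_i)\lambda$ holds in the sense of distributions. So $\lambda$ has a smooth density. By the same equation, this density has no zeros on a connected chart, since it does not vanish identically.
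\end{proof}

\section{The Necessity of Constant Rank}\label{sect_nec}

For the converse of Theorem \ref{thm_chart}, we show that a drop in rank is incompatible with the estimate \eqref{eq_sobolev}.

\begin{lemma}\label{lemma_converse}
If $x_0$ is classical, then $\rho$ is constant near $x_0$.
\end{lemma}

\begin{proof}
Near $x_0$ the elements of $\LL$ are smooth vector fields, so $\rho$ is at most the dimension. By lower semicontinuity, it suffices to rule out that $d:=\rho(x_0)$ is smaller than the dimension. Suppose that it is, and take $Y_i$ and $\varphi_j$ from Lemma \ref{lemma_frame}.

For $Z_1,\dots,Z_k\in\LL$, the functional $a\mapsto(Z_1\cdots Z_ka)(x_0)$ is a linear combination of the functionals $(Y^\beta a)(x_0)$ with $|\beta|\leq k$. This follows by induction on $k$. Indeed, the factors can be reordered at the cost of shorter words. Each factor is a constant combination of the $Y_i$, plus an element of $\LL$ that vanishes at $x_0$. A word whose leftmost factor vanishes at $x_0$ contributes nothing.

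Fix an integer $M>2k_0$, and choose a real $\psi\in\A$ with $d\psi(x_0)\neq0$ and $Y_i\psi(x_0)=0$ for all $i$. Let $F$ be a polynomial with $\partial^\beta F(\varphi(x_0))=Y^\beta\psi(x_0)$ for $|\beta|\leq M$. Then $f:=\psi-F(\varphi)$ satisfies
$$
df(x_0)\neq0\quad\text{and}\quad\delta^\alpha f(x_0)=0\ \text{ for }|\alpha|\leq M.
$$
Take $\theta\in C_c^\infty(-1,1)$ with $\theta(0)=1$, and a cutoff $\chi$ with $\chi(x_0)=1$, supported in a small chart on which $df\neq0$. For $0<r<1$, put
$$
a_r:=\chi\prod_{|\alpha|<M}\theta\big(r^{|\alpha|-M}\delta^\alpha f\big).
$$
Then $a_r(x_0)=1$. On the support of $a_r$ we have $|\delta^\alpha f|\leq C_\alpha r^{M-|\alpha|}$ for every word $\alpha$, so $|\delta^\gamma a_r|\leq C_\gamma r^{-|\gamma|}$. This support lies in $\{|f|\leq r^M\}$, and therefore has measure $O(r^M)$. Now \eqref{eq_sobolev} gives $1\leq Cr^{M/2-k_0}$, which is false for small $r$.
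\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_structure}]
Part (1) follows from Lemmas \ref{lemma_frechet} and \ref{lemma_rank}, and part (2) from Theorem \ref{thm_chart} and Lemma \ref{lemma_converse}. The function $\rho$ is bounded, integer-valued and lower semicontinuous. In any nonempty open set, the points where it attains its maximum thus form a nonempty open subset of $\Omega$. So $\Omega$ is dense.

The charts on $\Omega$ are compatible, since their coordinates lie in $\A$. The claims about $e$ and $D$ follow from \eqref{eq_L}, and the bracket condition from the equality of rank and dimension. If $\Omega=X$, then a partition of unity gives $\A=C^\infty(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_oriented}]
By Lemma \ref{lemma_rank} we have $\rho\leq p$. For $Z_1,\dots,Z_p\in\LL$, put
$$
\omega(Z_1,\dots,Z_p):=\sum a^0(Z_1a^1)\cdots(Z_pa^p).
$$
This is the pairing of $c$ with the cup product $Z_1\cup\cdots\cup Z_p$ of Hochschild cocycles. The identity $Z^2(ab)-aZ^2b-(Z^2a)b=2(Za)(Zb)$ shows that $Z\cup Z$ is a coboundary. Since $c$ is a cycle, $\omega$ vanishes when two adjacent arguments agree, so it is alternating. By \eqref{eq_L},
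$$
i^p\pi_D(c)=\sum\omega(\delta_{j_1},\dots,\delta_{j_p})\,Q_{j_1}\cdots Q_{j_p}.
$$
The left side is nonzero at every point, because $\pi_D(c)^2=e$. So $\rho\equiv p$, Theorem \ref{thm_structure} applies, and $\omega$ is a nowhere vanishing $p$-form.
\end{proof}

\section{The Case of Collapsing Tori}\label{sect_example}

We now prove Theorem \ref{thm_example}. Write $(x,y)$ for points of $\T\times\T^2$. On each arc $I=(x_I,x_I+l)$ of $\T\setminus K$, put
$$
s(x)=\frac{l}{2\pi}\sin\frac{\pi(x-x_I)}{l}.
$$
Then $0<s\leq1$, the function $s$ is comparable to $\operatorname{dist}(\cdot,K)$, and $|s^{(j)}|\leq C_js^{1-j}$. All constants below are independent of $I$.

With $\gamma=(1+\sqrt5)/2$, let $v_+$ and $v_-$ be the unit vectors along $(1,\gamma)$ and $(-\gamma,1)$. Let $\partial_\pm$ be the corresponding derivatives in $y$, and put $k_\pm=k\cdot v_\pm$. For $k\in\Z^2\setminus\{0\}$ we have
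\begin{equation}\label{eq_dioph}
|k_+k_-|=|k_2^2-k_1k_2-k_1^2|/\sqrt5\geq1/\sqrt5.
\end{equation}
With the Pauli matrices $\sigma_j$, define
\begin{align*}
\A&:=\{a\in C^\infty(\T^3):\nabla_ya\text{ vanishes to infinite order on }K\times\T^2\},\\
\HH&:=L^2(\T^3,\lambda)\otimes\C^2,\qquad d\lambda:=(3\pi^2)^{-1}dx\,dy,\\
D&:=-i\big(\sigma_1\partial_x+\sigma_2s^{-2}\partial_++\sigma_3s^2\partial_-\big).
\end{align*}
Away from $K\times\T^2$, this is a Dirac operator for the metric $dx^2+s^4dy_+^2+s^{-4}dy_-^2$, whose volume form is $dx\,dy$. The three vector fields that occur in $D$ preserve $\A$. So $D$ is a symmetric operator on $\A^2$, with $[D,a]\in M_2(\A)$ and $[D,a]^2\in\A$.

By the Stone--Weierstrass theorem, the spectrum of $\A$ is $X_K$. Every sufficiently small neighbourhood of a point of $K$ is disconnected by removing that point, and contains open subsets of $\R^3$. So $X_K$ is not locally Euclidean there.

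It remains to identify the smooth vectors, count the eigenvalues, and estimate $[|D|,a]$. All three rest on one set of inequalities.

\subsection{Fourier modes}

On the mode $e^{ik\cdot y}$, the operator $D$ acts as
$$
D_k=-i\sigma_1\partial_x+M_k,\qquad M_k=k_+s^{-2}\sigma_2+k_-s^2\sigma_3.
$$
We have $M_k^2=\mu_k^2$, where $\mu_k:=(k_+^2s^{-4}+k_-^2s^4)^{1/2}$. For $k\neq0$, it follows from \eqref{eq_dioph} that
\begin{equation}\label{eq_mu}
\mu_k\geq|k|s^2,\qquad\mu_k\geq\frac{1}{\sqrt5\,|k|s^2},\qquad|M_k'|+|\mu_k'|\leq\frac{C\mu_k}{s}.
\end{equation}

\begin{lemma}\label{lemma_modes}
For $k\neq0$ and compactly supported $f\in H^1(I;\C^2)$, we have
\begin{gather}
\int_I\mu_k|f|^2dx\leq\sqrt2\,\|f\|\,\|D_kf\|,\qquad\|f\|_\infty^2\leq C\|f\|\,\|D_kf\|,\label{eq_ab}\\
|k|^{1/3}\|f\|\leq C\|D_kf\|,\qquad\|s^{-2}f\|\leq C|k|^2\|D_kf\|,\label{eq_cd}
\end{gather}
where $\|\cdot\|$ is the norm of $L^2(I,dx)$.
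\end{lemma}

\begin{proof}
The unitary matrix $\Sigma=(\operatorname{sgn}(k_+)\sigma_2+\operatorname{sgn}(k_-)\sigma_3)/\sqrt2$ anticommutes with $\sigma_1$, so $-i\Sigma\sigma_1\partial_x$ is skew-symmetric. Hence
$$
\re\langle\Sigma f,D_kf\rangle=\frac1{\sqrt2}\int_I\big(|k_+|s^{-2}+|k_-|s^2\big)|f|^2dx,
$$
which gives the first inequality. The second follows from $\|f\|_\infty^2\leq2\int|f||f'|$ and $|f'|\leq|D_kf|+\mu_k|f|$.

By \eqref{eq_mu}, the set $I\cap\{\mu_k\leq R\}$ has length at most $C(R/|k|)^{1/2}$. Splitting $\int|f|^2$ along this set and using \eqref{eq_ab}, we get
$$
\|f\|^2\leq C\big((R/|k|)^{1/2}+R^{-1}\big)\|f\|\,\|D_kf\|.
$$
The choice $R=|k|^{1/3}$ gives the third inequality. Lastly, integration by parts gives
$$
\|D_kf\|^2\geq\|\mu_kf\|^2-\int_I|M_k'||f|^2dx,
$$
and \eqref{eq_mu} gives $|M_k'|\leq C|k|^{1/2}\mu_k^{3/2}\leq\frac12\mu_k^2+C|k|^2$. Together with the third inequality, this yields $\|\mu_kf\|\leq C|k|\,\|D_kf\|$. The fourth now follows from \eqref{eq_mu}.
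\end{proof}

From here on, $\chi:\R\to[0,1]$ is a fixed smooth function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\begin{lemma}\label{lemma_smoothvectors}
$D$ is essentially self-adjoint on $\A^2$, and $\HH_\infty=\A^2$.
\end{lemma}

\begin{proof}
Let $k\neq0$ and $N\geq0$. Suppose that $s^{-N}f$ and $s^{-N}D_kf$ lie in $L^2(I)$, where $D_k$ acts on distributions. Apply the last inequality of \eqref{eq_cd} to $\chi(s/\e)s^{1-N}f$. The derivative of the scalar factor is $O(s^{-N})$, uniformly in $\e$. Letting $\e\to0$, we get
\begin{equation}\label{eq_bootstrap}
\|s^{-N-1}f\|\leq C_N|k|^2\big(\|s^{-N}D_kf\|+\|s^{-N}f\|\big).
\end{equation}
For $N=0$, this implies that $\chi(s/\e)f\to f$ in the graph norm. So the minimal and maximal realisations of $D_k$ on $I$ coincide. Call this self-adjoint operator $D_{k,I}$. Lemma \ref{lemma_modes} holds on its whole domain.

Let $\bar D$ be the direct sum of the $D_{k,I}$ and of $D_0=-i\sigma_1\partial_x$ on $\T$. Since $K$ is a null set, $\bar D$ is a self-adjoint operator on $\HH$. It extends $D$, so $\A^2$ consists of smooth vectors of $\bar D$.

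Conversely, let $\xi=\sum_k\xi_k(x)e^{ik\cdot y}$ be a smooth vector of $\bar D$. Then $\xi_0\in C^\infty(\T)^2$. By \eqref{eq_cd}, the norms $\|D_k^m\xi_k\|$ decay faster than any power of $|k|$. By induction using \eqref{eq_bootstrap}, so do the norms $\|s^{-N}D_k^m\xi_k\|$, for all $N$ and $m$. The identity $\partial_x=i\sigma_1(D_k-M_k)$ then gives the same decay for $\|s^{-N}\partial_x^m\xi_k\|$.

Hence $\chi(s/\e)(\xi-\xi_0)$ converges to $\xi-\xi_0$ in every Sobolev space of $\T^3$. So $\xi-\xi_0$ is smooth and vanishes to infinite order on $K\times\T^2$, that is, $\xi\in\A^2$. As the smooth vectors form a core, $\bar D$ is the closure of $D$.
\end{proof}

We write $D$ for its closure. Conditions (O) and (F) now hold. Part (3) of Theorem \ref{thm_example} holds with $J\xi=\sigma_2\bar\xi$.

\subsection{Eigenvalue asymptotics}

\begin{lemma}\label{lemma_weyl}
For every $a\in C(X_K)$ we have $\Lambda^{-3}\Tr(a\Pi_\Lambda)\to\int a\,d\lambda$ as $\Lambda\to\infty$. Consequently {\rm (D)} and {\rm (AC)} hold with $p=3$.
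\end{lemma}

\begin{proof}
{\em Step 1:\ Upper bounds}.\ Let $k\neq0$ and $\Lambda\geq1$. Let $f_1,\dots,f_N$ be orthonormal in the spectral subspace of $D_k=\bigoplus_ID_{k,I}$ for $[-\Lambda,\Lambda]$. By \eqref{eq_ab},
$$
\sum_j|f_j(x)|^2\leq C\Lambda\quad\text{and}\quad\sum_j\int\mu_k|f_j|^2dx\leq\sqrt2\,\Lambda N.
$$
For a Borel set $G\subset\T$ and $R\geq1$, it follows that
\begin{equation}\label{eq_local}
\sum_j\int_G|f_j|^2dx\leq C\Lambda\,\big|G\cap\{\mu_k\leq R\Lambda\}\big|+\frac{\sqrt2\,N}{R}.
\end{equation}
Taking $G=\T$ and $R=4$ gives $N\leq C\Lambda\,|\{\mu_k\leq4\Lambda\}|$.

For each $x\notin K$, the points $(k_+s^{-2},k_-s^2)$ form a lattice in $\R^2$. By \eqref{eq_dioph}, its nonzero vectors have length at least $(2/\sqrt5)^{1/2}$. So at most $Cr^2$ modes satisfy $\mu_k(x)\leq r$, for $r\geq1$. Summing over $k$, and adding $O(\Lambda)$ for the zero mode, we get $\NN(\Lambda)\leq C\Lambda^3$. Summing \eqref{eq_local} then gives
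\begin{equation}\label{eq_tail}
\limsup_{\Lambda\to\infty}\Lambda^{-3}\Tr(1_{G\times\T^2}\Pi_\Lambda)\leq C\big(|G|R^2+R^{-1}\big).
\end{equation}

{\em Step 2:\ The classical part}.\ Let $a\geq0$ be smooth and compactly supported in $(\T\setminus K)\times\T^2$. Replace $s$ by a positive smooth function on $\T$ that agrees with $s$ near the projection of $\operatorname{supp}a$. This defines an operator $D'$ of Dirac type on $\T^3$, whose metric again has volume form $dx\,dy$.

Let $h$ be an even Schwartz function whose Fourier transform has compact support. By finite propagation speed (Lemma \ref{lemma_energy}), we have $h(D/\Lambda)a=h(D'/\Lambda)a$ for large $\Lambda$. The local Weyl law for $D'$ on the closed manifold $\T^3$ (see \cite{Gilkey}) gives
$$
\Lambda^{-3}\Tr\big(a\,h(D/\Lambda)\big)\longrightarrow\frac{2}{(2\pi)^3}\int a\,dx\,dy\int_{\R^3}h(|\zeta|)\,d\zeta.
$$
By the bound on $\NN$ and by density, this extends to all even Schwartz functions. Approximating $1_{[-1,1]}$ from above and below gives $\Lambda^{-3}\Tr(a\Pi_\Lambda)\to\int a\,d\lambda$. The general case follows from \eqref{eq_tail}, since $|\{s<\e\}|\to0$ as $\e\to0$.

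\vspace{.05in}
{\em Step 3:\ The Dixmier trace}.\ Let $(\xi_j)$ be an orthonormal eigenbasis of $(\ker D)^\perp$, with eigenvalues $t_j$ ordered by increasing modulus. Since $|D|^{-3}$ is of weak trace class, $\Tr_\omega(a|D|^{-3})$ is a generalised limit of
$$
\frac1{\log N}\sum_{j\leq N}\langle\xi_j,a\xi_j\rangle\,|t_j|^{-3};
$$
see \cite[\S11.2]{LSZ}. By Step 2 and summation by parts, the sum over $|t_j|\leq\Lambda$ equals $(3\int a\,d\lambda+o(1))\log\Lambda$. Since $\log\NN(\Lambda)\sim3\log\Lambda$, the limit is $\int a\,d\lambda$.
\end{proof}

\subsection{Lipschitz regularity}

The last lemma completes the proof of Theorem \ref{thm_example}.

\begin{lemma}
The operator $[|D|,a]$ is bounded, for every $a\in\A$.
\end{lemma}

\begin{proof}
{\em Step 1:\ Off-diagonal decay}.\ We claim that for $B\in M_2(\A)$ and $\Lambda,R\geq1$,
\begin{equation}\label{eq_offdiag}
\|(1-\Pi_{R^2\Lambda})B\Pi_\Lambda\|\leq C_BR^{-1/2}.
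\end{equation}
Let $\xi$ be a unit vector in the range of $\Pi_\Lambda$. It has finitely many modes. With $r=R\Lambda$, define $\eta\in\A^2$ by $\eta_0=\xi_0$ and
$$
\eta_k=\theta_k\xi_k,\qquad\theta_k:=\chi(rs)\big(1-\chi(\mu_k/r)\big),\qquad k\neq0.
$$
We have $\theta_k=1$ outside $\{s<2/r\}\cup\{\mu_k>r\}$, and $I\cap\{s<2/r\}$ has length $O(1/r)$. Apply \eqref{eq_ab} for each $k$ and $I$, and sum using the Cauchy--Schwarz inequality. This gives
$$
\|\xi-\eta\|^2\leq Cr^{-1}\|\xi\|\,\|D\xi\|\leq C/R.
$$
On the support of $\theta_k$ we have $\mu_k\leq2r$ and $s\geq1/r$, so $|\theta_k'|\leq Cr$ by \eqref{eq_mu}. Using $|\xi_k'|\leq|D_k\xi_k|+\mu_k|\xi_k|$, we find that $\partial_x\eta$, $s^{-2}\partial_+\eta$ and $s^2\partial_-\eta$ all have norm at most $Cr$. Hence $\|DB\eta\|\leq C_Br$, and
$$
\|(1-\Pi_{R^2\Lambda})B\xi\|\leq\|B\|\,\|\xi-\eta\|+\frac{\|DB\eta\|}{R^2\Lambda}\leq C_BR^{-1/2}.
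$$

{\em Step 2:\ Dyadic blocks}.\ Put $P_0=\Pi_1$ and $P_j=\Pi_{2^j}-\Pi_{2^{j-1}}$ for $j\geq1$. Let $B=[D,a]$. Applying \eqref{eq_offdiag} to $B$ and $B^*$ gives $\|P_iBP_j\|\leq C2^{-|i-j|/4}$.

Let $E_+$ and $E_-$ be the spectral projections of $D$ onto $[0,\infty)$ and $(-\infty,0)$. Then $E_\pm[|D|,a]E_\pm=\pm E_\pm BE_\pm$ is bounded. For the mixed terms, put $S=P_iE_+aE_-P_j$. We have
$$
P_iE_+BE_-P_j=|D|S+S|D|,\qquad P_iE_+[|D|,a]E_-P_j=|D|S-S|D|.
$$
If $m:=\max(i,j)\geq1$, then the first equation gives
$$
S=\int_0^\infty e^{-t|D|}P_iE_+BE_-P_j\,e^{-t|D|}\,dt,\qquad\|S\|\leq2^{1-m}\|P_iBP_j\|.
$$
The second then gives $\|P_iE_+[|D|,a]E_-P_j\|\leq4\|P_iBP_j\|$. The block $i=j=0$ has norm at most $2\|a\|$. So $E_+[|D|,a]E_-$ is bounded by Schur's test, and the same argument applies to $E_-[|D|,a]E_+$.
\end{proof}

\end{document}
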